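\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\ch}{ch}
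\DeclareMathOperator{\gr}{gr}
\begin{document}

\begin{center}
{\bfseries\Large A Fourier transform for ramified Lagrangians\\[6pt]
and the Hodge conjecture for\\[6pt]
Kuga--Satake varieties of rank seven}\\[14pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}\small {\sc Abstract.}
We extend the fibrewise Fourier transform on Lagrangian torus fibrations to ramified supports and to a B-field. The supports are complex Lagrangian subvarieties of an abelian variety, and they carry quantized modules in place of local systems. We construct ramified supports from exact triangles on abelian surfaces. Their transforms give new algebraic cycles, and we deduce the Hodge conjecture for all powers of the Kuga--Satake variety of any polarized Hodge structure of K3 type and rank at most seven. This covers the Kuga--Satake varieties of all K3 surfaces of Picard number at least 15.
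\end{quote}

\section{Introduction}

Since the work of Strominger, Yau and Zaslow \cite{SYZ}, mirror symmetry has been expected to turn Lagrangian submanifolds into coherent sheaves by a Fourier transform along a torus fibration. For smooth fibrations and unramified supports, such a transform was constructed by Arinkin and Polishchuk \cite{AP} and by Bruzzo, Marelli and Pioli \cite{BMP}. Three of the problems raised in \cite{BMP} were to allow ramified supports, to include a B-field, and to relate the construction to the transform of $\mathcal D$-modules of Laumon and Rothstein \cite{La,Ro}.

One reason to want ramified supports is that their transforms could provide algebraic cycles which are not generated by divisors. The difficulty is that holomorphic discs may obstruct a ramified Lagrangian. Lekili and Sheridan \cite{LS} report that three recent OpenAI manuscripts, which sought cases of the Hodge conjecture through mirror symmetry, break down at the construction of an unobstructed Lagrangian.

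Here we use complex Lagrangians, for which no disc corrections are expected \cite{SV}. Following Kapustin \cite{Ka}, we treat the branes as modules over a deformation quantization. The three problems above can then be handled together, with no Floer theory, and we obtain the following result. Recall that a rational Hodge structure $H$ of weight two is \emph{of K3 type} if $h^{2,0}=1$. If $H$ is polarized, its Kuga--Satake variety $\KS(H)$ is an abelian variety whose first homology is the even Clifford algebra $\Cl^+(H)$ \cite{KuS}.

\begin{thm}\label{main}
Let $H$ be a polarized rational Hodge structure of K3 type with $\dim H\le7$. Then the Hodge conjecture holds for every power of $\KS(H)$.
\end{thm}

The theorem applies to the transcendental lattice of every projective K3 surface of Picard number at least 15, and of every projective hyperk\"ahler manifold of O'Grady's six-dimensional type. For very general $H$ of rank seven, $\KS(H)$ is isogenous to a power of a simple abelian eightfold with Hodge group a form of $\Spin(2,5)$. These eightfolds move in five-dimensional families, one for each definite quaternion algebra over $\Q$. They carry a five-dimensional space of exceptional Hodge classes of codimension two, as well as Weil classes for each quadratic subfield of the quaternion algebra.

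The closest earlier results concern rank six. There, for forms of Witt index two, $\KS(H)$ is isogenous to a power of a Weil fourfold of discriminant one. Markman proved that its Weil classes are algebraic \cite{M1}, and Floccari treated all its powers \cite{Fl}. Markman has since proved the Hodge conjecture for abelian varieties of dimension at most five \cite{M2}. Proofs have been announced for CM abelian varieties \cite{O1}, for powers of split Weil sixfolds \cite{O2}, and for products of K3 surfaces \cite{O3}; see \cite{LS} for the failure of some manuscripts of this series. We use none of these results, and we know of no valid earlier proof of Theorem \ref{main}.

Our strategy follows \cite{M1} in one respect: we deform a complex whose discriminant is invariant under a spin group. The way the complex is constructed and deformed is different. The transform is a variant of the noncommutative Fourier--Mukai duality of \cite{BBP}, and the periods of the dual family are those predicted in \cite{GLO}. Nonlinear Lagrangian surfaces in Weil fourfolds were found by Schoen \cite{Sc} for the field $\Q(\sqrt{-3})$.

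The paper is organized as follows. In section \ref{transform} we define the transform. Its source is a Lagrangian on which a six-dimensional quadratic space $T$ of cohomology classes vanishes. The quantization parameter and the B-field then move the dual family through tori with periods in $T\oplus U$, where $U$ is a hyperbolic plane. We show that a ramified support has a transform with nonzero discriminant.

In section \ref{ramified} we construct ramified supports for each imaginary quadratic field. Section \ref{cycles} contains the proof of Theorem \ref{main}, and in section \ref{conclusions} we comment on what remains open. Two longer proofs are given in the Appendices.

\section{The transform\label{transform}}

We first describe the dual family and recall the results on quantization that we need. The transform is constructed in section \ref{poincare}.

\subsection{The geometric setting\label{setting}}

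Fix an integer $d\ge3$ and the rational quadratic space
$$T=U^{2}\oplus\langle-2\rangle\oplus\langle-2d\rangle,\qquad q(\tau)=(\tau,\tau).$$
Let $A=V/\Lambda$ be an abelian fourfold, with dual $\hat A$. We regard classes in $H^2(A,\Q)$ as skew maps $\Lambda_\Q\to\Lambda^\vee_\Q$. The following notion is a rational version of the $k$-symplectic structures of \cite{SoV}.

\begin{defin}
A \emph{$T$-structure} on $A$ consists of a linear map $T\to H^2(A,\Q)$, which we omit from the notation, and an element $\sigma\in T_\C$, such that:
\begin{itemize}
\item[(T1)] there is a linear map $\tau\mapsto\tau^\sharp\in\Hom(\Lambda^\vee_\Q,\Lambda_\Q)$ with $\tau^\sharp\tau=q(\tau)\,\mathrm{id}$;
\item[(T2)] $q(\sigma)=0$, $(\sigma,\bar\sigma)>0$, and $\sigma$ is a holomorphic symplectic form on $A$.
\end{itemize}
\end{defin}

The operators $\tau^\sharp\tau'$ make $\Lambda_\Q$ a module over $\Cl^+(T)$. This algebra is central simple of degree 4 over $\Q(\sqrt{-d})$, and $\dim\Lambda_\Q=8$. Hence the module is irreducible.

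Set $\Gamma=\Lambda\oplus\Lambda^\vee$ and $W=T\oplus U$. The operators
$$\gamma(\tau)(u,\xi)=(\tau^\sharp\xi,\tau u),\qquad \epsilon(u,\xi)=(u,-\xi)$$
anticommute, with $\gamma(\tau)^2=q(\tau)$ and $\epsilon^2=1$. So $\Gamma_\Q$ is a module over $\Cl(T\oplus\langle1\rangle)\simeq\Cl^+(W)$, and $\Spin(W)$ acts on it.

For a suitable isotropic basis $e,f$ of $U$ with $(e,f)=1$, the map $(u,\xi)\mapsto(u,\xi+\tau u)$ lies in $\Spin(W)$ and sends $e$ to $e+\tau-\frac12q(\tau)f$. The stabilizer of the line $\C e$ preserves $\Lambda_\C\oplus0$. We therefore have an equivariant holomorphic map $z\mapsto F_z\subset\Gamma_\C$, defined on the quadric of isotropic lines in $W_\C$, with
\begin{equation}\label{graph}
F_z=\{(u,\tau u): u\in\Lambda_\C\}\qquad\text{for } z=e+\tau-\tfrac12q(\tau)f.
\end{equation}
Equivalently, $F_z$ is the common kernel of the elements $zw\in\Cl^+(W_\C)$ with $w\perp z$.

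For a positive integer $m$ let
$$T_m=T\oplus\Q(e-mf)\simeq T\oplus\langle-2m\rangle.$$
This space has signature $(2,5)$. Let $D_m$ be the component of its period domain which contains $\sigma$. For $z\in D_m$, the subspace $F_z$ is the Kuga--Satake Hodge filtration on the $\Cl^+(T_m)$-module $\Gamma_\Q$. Thus the tori
$$A_z=\Gamma_\C/(F_z+\Gamma),\qquad z\in D_m,$$
are abelian eightfolds with a $\Spin(T_m)$-invariant polarization. Since $\Cl^+(T_m)$ is simple, $A_z$ and $\KS(T_m,z)$ have isogenous powers. Taking $\tau=\sigma/t$ in (\ref{graph}) and letting $t\to0$ gives $A_\sigma=A\times\hat A$.

\subsection{Quantized modules}

Let $R=\C[[\hbar]]$ and $K=\C((\hbar))$. We use the language of DQ-algebroids and their coherent modules \cite{KS2}. We write $\gr$ for derived reduction modulo $\hbar$, and $\cM_K$ for $\cM\otimes_RK$. The following results are known.

\begin{itemize}
\item[(Q1)] The composition of two bounded coherent kernels along a compact manifold is bounded and coherent. It commutes with $\gr$, and its support lies in the composition of the supports \cite[Ch.~3]{KS2}.

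\item[(Q2)] A complex symplectic manifold $X$ has a canonical DQ-algebroid $\cA_X$, glued from the Moyal algebras of Darboux charts \cite{PS}. It is compatible with products \cite{KS1}. On a torus, where the charts differ by translations, it is the Moyal algebra.

\item[(Q3)] A smooth Lagrangian $P\subset X$ supports a simple $\cA_X$-module $\cL$, twisted by the $\{\pm1\}$-gerbe of square roots of $\omega_P$ \cite{DS}. Here simple means that $\cL$ has no $\hbar$-torsion and $\gr\cL$ is invertible on $P$. One has $\RHom(\cL_K,\cL_K)\simeq K_P$, the constant sheaf.

\item[(Q4)] If $\cM$ is coherent, the support of $\cM_K$ is coisotropic (Gabber's theorem, \cite[\S2.3]{KS2}). If $\cM_K$ and $\cN_K$ have Lagrangian supports, then $\RHom(\cN_K,\cM_K)[\frac12\dim X]$ is a perverse sheaf \cite[\S7.2]{KS2}.
\end{itemize}

\subsection{Lagrangian supports}

For $\tau\in T_\C$ set $\tau^-=p_1^*\tau-p_2^*\tau$. We give $A\times A$ the symplectic form $\sigma^-$. The difference map $\delta\colon A\times A\to A$ is then a Lagrangian torus fibration.

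\begin{defin}
A coherent $\cA_{A\times A}$-module $\cM$ without $\hbar$-torsion is \emph{admissible} if, for every $\tau\in T$, the class $\tau^-$ restricts to zero in the rational cohomology of its support. It is \emph{ramified} if some irreducible component of its support is not a translate of an abelian subvariety.
\end{defin}

The support of an admissible module is isotropic, because an exact holomorphic form on a smooth projective variety vanishes. By (Q4) it is Lagrangian, of pure dimension four.

\begin{lemma}\label{support}
Let $Z$ be an irreducible component of the support of an admissible module. Either $\delta(Z)=A$, or $Z$ is a fibre of $\delta$.
\end{lemma}

\begin{proof}
Suppose that $\delta(Z)\ne A$. At a general point of $Z$ lying over $x$, the vertical tangent space of $Z$ is the $\sigma$-annihilator of $T_x\delta(Z)$. It is therefore constant along the fibre. So a general fibre is a union of translates of a nonzero abelian subvariety $A''$, which by countability does not depend on $x$. It follows that $Z$ is invariant under $A''$, and that $\delta(Z)$ is a translate of an abelian subvariety $A'$ of complementary dimension.

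Pull $\tau^-$ back by the action $A''\times Z\to Z$. Its mixed K\"unneth component vanishes, so that $\tau(H_1(A'),H_1(A''))=0$. When $q(\tau)\neq0$, the space $H_1(A'',\Q)$ is then exactly the $\tau$-annihilator of $H_1(A',\Q)$. Hence all the operators $\tau^\sharp\tau'$ preserve it. By irreducibility $A''=A$.
\end{proof}

\subsection{The Poincar\'e module and the B-field\label{poincare}}

In the rest of section \ref{transform} we pull all modules back by the isogeny $(x,y)\mapsto(y+x,y-x)$, and use $x$ as the base coordinate. Up to a constant factor, $\tau^-$ becomes the mixed class $\tau(dx,dy)$.

Let $\cM$ be admissible. We denote by $\cF\in D^b(A\times\hat A)$ the ordinary Fourier--Mukai transform of $\gr\cM$ in the variable $y$. Its \emph{discriminant} is the class
$$\kappa=\ch_2(\cF\otimes\cF^\vee)\in H^4(A\times\hat A,\Q)=\textstyle\bigwedge^4\Gamma_\Q^\vee.$$
We are going to deform $\cF\otimes\cF^\vee$.

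For $x_0\in V$ and $\xi\in\Lambda_\C^\vee$, let $\cP(x_0,\xi)$ be the sheaf on $\{x_0\}\times A\subset V\times A$ whose sections are the functions $s\in\cO_V[[\hbar]]$ with
$$s(y+\lambda)=e^{2\pi i\xi(\lambda)}s(y),\qquad\lambda\in\Lambda.$$
After rescaling $\hbar$ once and for all, this is a module over the Moyal algebra. The functions of $y$ act by multiplication, and $\sigma(x,\cdot)$ acts by $\sigma(x_0,\cdot)-\frac{\hbar}{2\pi i}d_y$. The parameters $x_0,\xi$ may depend formally on $\hbar$. For $v\in V$, multiplication by $e^{2\pi i\sigma(v,y)}$ is an isomorphism
\begin{equation}\label{gauge}
\cP(x_0,\xi)\simeq\cP(x_0+\hbar v,\xi+\sigma v).
\end{equation}

A \emph{B-field} is an element $c\in\hbar\,T_\C[[\hbar]]$. For $\lambda\in\Lambda$, let $L_{c\lambda}$ be the rank one local system of $R$-modules on $V\times A$ with monodromy $e^{2\pi i\,c\lambda}$, and let $t_\lambda$ be the translation of $V$ by $\lambda$. A \emph{$c$-twisted module} on $A\times A$ is a module $\cN$ on $V\times A$ together with isomorphisms $t_{\lambda*}\cN\otimes L_{c\lambda}\simeq\cN$ compatible with addition in $\Lambda$. These are the modules twisted by a gerbe with band $1+\hbar R$, whose class has logarithm $\pm2\pi i\,c(dx,dy)$.

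The sum
\begin{equation}\label{sum}
\bigoplus_{\lambda\in\Lambda}\cP(x_0+\lambda,\xi+c\lambda)
\end{equation}
is a $c$-twisted module. By (\ref{gauge}), up to isomorphism it depends only on the image of $(x_0,\xi)$ in
$$\hat X_c=\frac{V\oplus\Lambda^\vee_\C}{\{(\hbar v,\sigma v):v\in V\}+\{(\lambda,\mu+c\lambda):(\lambda,\mu)\in\Gamma\}}\,.$$
This is a formal family of complex tori over $R$, with special fibre $A\times\hat A$ and lattice $\Gamma$. The kernel of the map from $\Gamma\otimes R$ to its Lie algebra consists of the pairs $(u,\xi)$ with $u^{1,0}=\hbar v$ and $\xi+cu=\sigma v$ for some $v$. Over $K$ this is the graph of
\begin{equation}\label{period}
\tau=\sigma/\hbar-c\in T\otimes K.
\end{equation}

\begin{prop}\label{deform}
For every B-field $c$ there is a bounded coherent complex on $\hat X_c$ whose derived restriction to the special fibre is $\cF\otimes\cF^\vee$.
\end{prop}

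\begin{proof}
Cover $\hat X_c$ by open sets over which the quotient map from $V\oplus\Lambda_\C^\vee$ has a section. On each of them the modules (\ref{sum}) form a coherent kernel, and on overlaps (\ref{gauge}) identifies these kernels. An endomorphism of such a kernel commutes with $y$ and $d_y$, and so is a function on $\hat X_c$. The identifications thus satisfy the cocycle condition up to invertible functions.

We obtain a gerbe on $\hat X_c$, which we regard as a DQ-algebroid, and a global kernel $\cP_c$ twisted by it. The reduction $\gr\cP_c$ is the relative Poincar\'e bundle. In particular the gerbe is trivial modulo $\hbar$.

Since $\cM$ is admissible, the class $c(dx,dy)$ vanishes on its support. The support therefore carries a $c$-twisted rank one local system which is trivial modulo $\hbar$. Tensoring $\cM$ with it gives a $c$-twisted coherent module $\cM_c$ with $\gr\cM_c=\gr\cM$.

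Let $\cF_c$ be the composition of $\cM_c$ with the dual of $\cP_c$. By (Q1) this is a twisted bounded coherent complex on $\hat X_c$. With the matching normalization of the Fourier--Mukai kernel, $\gr\cF_c=\cF$. The complex $\cF_c\otimes\cF_c^\vee$ is untwisted and has the required restriction.
\end{proof}

We call $\cF_c$ the \emph{Fourier transform} of $\cM$ with B-field $c$. If one fixes $x_0=0$, the modules $\cP(0,\xi)$ are the flat line bundles on $A$, which form the kernel of \cite{La,Ro}.

\subsection{The discriminant}

\begin{prop}\label{nonzero}
If $\cM$ is ramified, then $\kappa\ne0$.
\end{prop}

\begin{proof}
Let $Z$ be the effective four-dimensional cycle of $\gr\cM$, and let $\wp(y,\xi)$ be the first Chern class of the Poincar\'e bundle. Put
$$z_j=\frac1{j!}\int_y[Z]\,\wp^j\in H^j(A)\otimes H^j(\hat A).$$
Then $r=z_0$ is the degree of $Z$ over the base. It is positive by Lemma \ref{support}.

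The higher terms of $\ch(\gr\cM)$ contribute to $\ch\cF$ only in K\"unneth bidegrees $(j+2l,j)$ with $l>0$. So the component of $\kappa$ in $H^2(A)\otimes H^2(\hat A)$ is $2rz_2-z_1^2$.

Since $z_1$ is a Hodge class, $z_1=r\,\wp(\phi x,\xi)$ for some $\phi\in\End(A)_\Q$. Expanding the square gives
$$2rz_2-z_1^2=r\int_y[Z]\,\wp(y-\phi x,\xi)^2.$$
Choose ample classes $\vartheta$ on $A$ and $\hat\vartheta$ on $\hat A$. The class $\vartheta'=-\int_\xi\wp^2\hat\vartheta^3$ is ample on $A$, and
$$\int_{A\times\hat A}\kappa\,\vartheta^3\hat\vartheta^3=-r\int_Zx^*\vartheta^3\,(y-\phi x)^*\vartheta'.$$
Every component of $Z$ contributes a nonnegative number to the last integral. Consider a component which is not a translate of an abelian subvariety. On it, $x$ is generically finite by Lemma \ref{support}, and $y-\phi x$ is not constant. Its contribution is therefore positive.
\end{proof}

\section{Ramified supports\label{ramified}}

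\subsection{A Lagrangian with parameters}

We first find a smooth Lagrangian in the product of $A$ with an auxiliary symplectic manifold.

\begin{prop}\label{lagr}
For every $d\ge3$ there exist an abelian fourfold $A$ with a $T$-structure, a smooth projective variety $Y$ with a linear map $\tau\mapsto\tau_Y\in H^2(Y,\Q)$, and a smooth connected subvariety $P\subset Y\times A$, with the following properties.
\begin{enumerate}
\item The class $\tau_Y+\tau$ vanishes on $P$ for all $\tau\in T$.
\item The class $\sigma_Y$ is a holomorphic symplectic form, and $P$ is Lagrangian for $\sigma_Y+\sigma$.
\item The bundle $\omega_P$ is the restriction of a line bundle of the form $L_Y\boxtimes L_A^{2}$.
\item The projection $a\colon P\to A$ is surjective, and $c_1(a_*\omega_P)$ is ample.
\end{enumerate}
\end{prop}

\begin{proof}
See Appendix A. The variety $Y$ is a product of two varieties of generalized Kummer type, and $P$ parametrizes exact triangles on an abelian surface.
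\end{proof}

\subsection{Eliminating the parameters}

Twist $\cA_Y$ by the gerbe of square roots of $L_Y$. By (Q2), (Q3) and property 3, there is a simple module $\cL$ on $P$ over the exterior product of this algebroid with the Moyal algebra of $A$. Let $\cL^\vee$ be its derived dual. Composition along $Y$ gives a bounded coherent complex
$$\cW=\cL\circ_Y\cL^\vee$$
on $(A\times A,\sigma^-)$. Let $\cM^i$ be the quotient of $\mathcal H^i(\cW)$ by its $\hbar$-torsion.

\begin{prop}\label{exist}
The modules $\cM^i$ are admissible, and at least one of them is ramified.
\end{prop}

\begin{proof}
The support of $\cW$ lies in the image of $P\times_YP\to A\times A$. By property 1 the class $\tau^-$ pulls back to zero on $P\times_YP$. A rational class on a smooth projective variety which vanishes on a projective variety mapping to it also vanishes on the image \cite[8.2.7]{De1}. This proves admissibility.

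Let $\cC$ be the diagonal bimodule, supported on the diagonal $\Delta\simeq A$. Near $\Delta$ it is resolved by the Koszul complex on the difference coordinates. The projection formula and (Q3) give, up to shifts,
\begin{equation}\label{trace}
\RHom(\cC_K,\cW_K)\simeq\cC_K\otimes^L\cW_K\simeq Ra_*(\cL_K^\vee\otimes^L\cL_K)\simeq Ra_*K_P.
\end{equation}
Thus $\cW$ determines the monodromy of the family $a\colon P\to A$. In Appendix B we show that, if no $\cM^i$ is ramified, then (\ref{trace}) forces $a_*\omega_P$ to have degree zero on a general complete intersection curve. This contradicts property 4.
\end{proof}

\section{Algebraic cycles\label{cycles}}

Fix a ramified admissible module, as given by Proposition \ref{exist}, and let $\kappa\neq0$ be its discriminant.

\begin{prop}\label{algebraic}
The class $\kappa$ is algebraic on $A_z$ for every $m$ and every $z\in D_m$. It is invariant under $\Spin(W)$.
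\end{prop}

\begin{proof}
The quotient $S$ of $D_m$ by a neat arithmetic subgroup is a smooth quasi-projective variety, and the $A_z$ form a projective abelian scheme over it. The fibre powers of its relative Hilbert scheme have countably many irreducible components, each proper over $S$. Let $S_1,S_2,\dots$ be the images of the components which do not dominate $S$.

For $c_1\in T_\C$ orthogonal to $\sigma$ and $\bar\sigma$, take the B-field
$$c=\hbar c_1+\frac{\frac12\hbar^3q(c_1)-m\hbar}{(\sigma,\bar\sigma)}\,\bar\sigma.$$
Then $q(\sigma/\hbar-c)=2m$. By (\ref{graph}) and (\ref{period}), $\hat X_c$ is the formal pullback of the family $\{A_z\}$ along the arc
$$z(\hbar)=\sigma-\hbar c+\hbar(e-mf)$$
in $D_m$. In affine coordinates on the quadric this arc is $(\hbar,-\hbar^2c_1)$. As $c_1$ varies, the arcs sweep out a set with nonempty interior. We may thus choose $c_1$ so that the arc lies in no $S_j$.

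By GAGA and Grothendieck's existence theorem, the cohomology sheaves of the complex in Proposition \ref{deform} are algebraic on the abelian scheme over $R$. The second Chern character of their alternating sum is a rational cycle whose restriction to the special fibre has class $\kappa$. Vertical components restrict to zero, so we may assume that all components are flat over $R$.

These components define an $R$-point of a fibre power of the Hilbert scheme. By the choice of $c_1$, an irreducible component containing this point dominates $S$. Every neighbourhood of the special point in that component then has an image with nonempty interior. Since cycle classes are locally constant in flat families, $\kappa$ is algebraic on $A_z$ for $z$ in a nonempty open subset of $D_m$. The locus where it is algebraic is a countable union of closed analytic subsets, so it is the whole of $D_m$.

In particular $\kappa$ is a Hodge class at every point of $D_m$, and hence is fixed by $\Spin(T_m)$. The groups $\Spin(T_1)$ and $\Spin(T_2)$ generate $\Spin(W)$.
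\end{proof}

For a polarized complex abelian variety, let $G$ be the subgroup of the symplectic group of $H_1$ which fixes all algebraic classes on all powers. Homological and numerical equivalence agree on these powers \cite{Li}, so their homological motives form a semisimple Tannakian category. Consequently the algebraic classes are exactly the $G$-invariants \cite{An}. The Hodge conjecture for all powers holds if and only if $G$ is the Hodge group.

\begin{proof}[Proof of Theorem \ref{main}]
Adding a negative definite summand of type $(1,1)$ to $H$ replaces $\KS(H)$ by a power, up to isogeny. Rescaling the form does not change the isogeny class. A rational form of signature $(2,5)$ contains $U^2$, so it is similar to $T_m$ for some $d\ge3$ and $m\geq1$. It therefore suffices to treat the varieties $A_z$ with $z\in D_m$.

Suppose first that $z$ is very general. The Hodge group is then $\Spin(T_m)$, and $\Gamma_\C=\mathbb S\otimes\C^2$, where $\mathbb S$ is the eight-dimensional spin representation. As $G$ fixes the endomorphisms and the polarization $\vartheta$, we have
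$$\Spin(7)\subset G_\C\subset O(\mathbb S).$$

Assume that $G_\C$ contains $SO(\mathbb S)$. By the first fundamental theorem of invariant theory, the $SO(\mathbb S)$-invariants in $\bigwedge^4\Gamma^\vee_\C$ are the multiples of $\vartheta^2$. Propositions \ref{nonzero} and \ref{algebraic} then show that $\Spin(W)$ fixes $\vartheta^2$. Being connected, it fixes $\vartheta$. But $W$ has signature $(3,5)$, so the positive plane defined by $z$ lies in a positive three-dimensional space. A rotation of that space reverses the orientation of the plane, and conjugates the complex structure of $A_z$ into its negative. Such an element cannot fix a polarization.

Hence $G_\C$ does not contain $SO(\mathbb S)$. The subalgebra $\mathfrak{spin}(7)\subset\mathfrak{so}(8)$ is maximal, and $\Spin(7)$ is its own normalizer in $O(8)$. We conclude that $G=\Spin(T_m)$.

Now let $z$ be arbitrary. By specialization all $\Spin(T_m)$-invariant classes on powers of $A_z$ are algebraic, so $G\subset\Spin(T_m)$. Since $\dim T_m$ is odd, every exterior power $\bigwedge^kT_m$ embeds equivariantly in $\Cl^+(T_m)\subset\End(\Gamma_\Q)$. Its Hodge classes are thus endomorphisms of $A_z$, and $G$ fixes them.

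Write $T_m=H_0\oplus H_1$, where $H_0$ consists of Hodge classes and $H_1$ is irreducible, with endomorphism field $E$. By Zarhin's theorem \cite{Za}, the Hodge group of $T_m$ is $SO_E(H_1)$ if $E$ is totally real, and $U_E(H_1)$ if $E$ is a CM field. In the first case it is the subgroup of $SO(T_m)$ fixing $H_0$ and the classes in $\det_EH_1$. In the second case it is the subgroup fixing $H_0$ and the imaginary elements of $E$, which lie in $\bigwedge^2H_1$.

So $G$ lies in the preimage of the Hodge group of $T_m$. That preimage is the Hodge group of $A_z$, because the latter contains $-1$. This completes the proof.
\end{proof}

\section{Conclusions\label{conclusions}}

We have defined a Fourier transform for quantized modules on ramified complex Lagrangians. It accepts any B-field in $T$, and the dual torus has period $\sigma/\hbar-c$. A Lagrangian attached to a quadratic space of rank six thereby produces algebraic cycles on the Kuga--Satake varieties of rank seven.

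In the language of homological mirror symmetry, $\sigma/\hbar-c$ is the complexified symplectic class of the real torus underlying $A$. The support remains Lagrangian in cohomology as this class varies, and the quantized module plays the part of an unobstructed brane.

Our result has two limitations. We do not prove that the correspondence between a K3 surface of Picard number 15 and its Kuga--Satake variety is algebraic. Nor do we reach rank eight. That would require ramified Lagrangians attached to a space of signature $(2,5)$, and abelian surfaces do not supply them.

\section*{Appendix A}

Here we prove Proposition \ref{lagr}. That exact triangles give Lagrangian correspondences is a familiar principle, see \cite{BD}. The stability argument for extensions is modelled on \cite{LLPZ}. The main point for us is that the correspondence is smooth when one of the three moduli spaces is an abelian variety.

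\smallskip\noindent\emph{The stability condition.}
Put $r=6d$ and $g=d+r^2$. Let $B$ be an abelian surface with $NS(B)=\Z h$ and $h^2=2g$. In its Mukai lattice consider the mutually orthogonal vectors
$$v_1=(1,0,-1),\qquad v_2=\pm(r,h,r),\qquad\eta=(g,rh,g),$$
of squares $2$, $2d$ and $-2gd$. Let $v_3=v_1+v_2$. The orthogonal complement of $v_1,v_2$ in $H^{\rm even}(B,\Q)$ is isometric to $T$, and we identify the two. It contains, after complexification, the class $\sigma$ of a holomorphic two-form on $B$.

For one choice of sign there is a stability condition on $D^b(B)$, in the distinguished component, with central charge
$$\zeta(v_1)=1,\qquad \zeta(v_2)=i,\qquad \zeta(\eta)=0.$$
The Mukai vector $w$ of a semistable object satisfies $w^2\ge0$. For both facts see \cite[\S15]{Br}.

The lattice $\Z v_1+\Z v_2$ is primitive, and $v_1,v_2,\eta$ span a sublattice of index $2d$ in the algebraic Mukai lattice. If $w\notin\Z v_1+\Z v_2$ and $|\zeta(w)|\le3$, then $w^2\le18d-g/(2d)<0$. Hence a semistable object with $|\zeta|\le3$ has charge in $\Z[i]$. In particular semistable objects of class $v_1,v_2,v_3$ are stable. We take them of phases $0,\frac12,\frac14$ respectively.

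Let $F',F''$ be stable, with phases satisfying $0<\varphi''-\varphi'<1$. Suppose that their charges have modulus at most $\sqrt2$ and form a basis of $\Z[i]$. Then every nonsplit extension $F'\to F\to F''$ is stable. Indeed, the charges of the Harder--Narasimhan factors of $F$ lie in the parallelogram spanned by $\zeta(F')$ and $\zeta(F'')$, so they are vertices of it. If $F$ were not semistable, its first factor would have charge $\zeta(F'')$ and would map isomorphically to $F''$, splitting the extension. Stability follows because $\zeta(F)$ is primitive.

We apply this to $(F_1,F_2)$ and to $(F_2[-1],F_3)$, where $F_j$ denotes a stable object of class $v_j$. A nonzero class in $\Ext^1(F_2,F_1)$ has a stable middle term, and a nonzero map $F_3\to F_2$ has a stable fibre.

\smallskip\noindent\emph{The moduli spaces.}
Let $M_j$ be the moduli space of the objects $F_j$. The group $A=B\times\hat B$ acts on it by translations and tensor products. We use the following results of \cite{Y1,Y2,MYY}.
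\begin{itemize}
\item $M_j$ is smooth and projective of dimension $v_j^2+2$. The Mukai homomorphism $\theta_j\colon v_j^\perp\to H^2(M_j)$ sends $\sigma$ to a symplectic form.
\item The determinants of an object and of its Fourier--Mukai transform define a map $\alpha_j\colon M_j\to A$, additive in exact triangles. It is equivariant with respect to an isogeny $\phi_j$ of $A$. The map $\alpha_1$ is an isomorphism, and for $j=2,3$ the fibre $Y_j$ is simply connected and irreducible symplectic.
\item The ample class on $M_2$ defined by the stability condition is a nonzero multiple of $\theta_2(v_1)$.
\end{itemize}

We claim that
\begin{equation}\label{hom}
\dim\Hom(F_3,F_2)\le1.
\end{equation}
Otherwise a pencil of maps would give a family of stable objects of class $v_1$ over $\PP^1$, namely the fibre of $F_3\boxtimes\cO(-1)\to F_2\boxtimes\cO$. Since $M_1$ contains no rational curve, this family would be of the form $F_1\boxtimes\cO(k)$. Comparing Chern characters gives $-v_3=kv_1$, which is false.

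\smallskip\noindent\emph{Smoothness.}
Fix $F_1$. Let $P_0$ be the projective scheme of pairs $(F_2,\C\varepsilon)$ with $0\ne\varepsilon\in\Ext^1(F_2,F_1)$. By the phases and Serre duality, $R\Hom(F_2,F_1)$ has cohomology only in degrees 1 and 2. Its Euler characteristic is zero. Locally on $M_2$ it is therefore a map $\cE_1\to\cE_2$ of vector bundles of equal rank, and $P_0\subset\PP(\cE_1)$ is the zero scheme of $\cO(-1)\to\cE_2$.

This section is transverse at $(F_2,\C\varepsilon)$ if composition with $\varepsilon$ maps $\Ext^1(F_2,F_2)$ onto $\Ext^2(F_2,F_1)$. The Serre dual map is the last arrow of the exact sequence
$$0\to\Hom(F_2,F_2)\to\Hom(F_3,F_2)\to\Hom(F_1,F_2)\to\Ext^1(F_2,F_2),$$
where $F_3$ is the extension defined by $\varepsilon$. That arrow is injective by (\ref{hom}). So $P_0$ is smooth of dimension $2d+1$.

In particular the projection $\nu\colon P_0\to M_2$ is not surjective. The determinant of $\cE_1\to\cE_2$ then defines an effective divisor $\Theta$ of class $\pm\theta_2(v_1)$, which must be nonzero and ample. The Koszul complex and adjunction give
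\begin{equation}\label{canonical}
\nu_*\cO_{P_0}=\cO_\Theta,\qquad\omega_{P_0}=\nu^*\cO(\Theta).
\end{equation}
By (\ref{hom}), the pair $(F_2,F_3)$ determines the triangle, also to first order. After normalizing the maps $\alpha_j$ by translations, $P_0$ is thus embedded in $M_2\times_AM_3$.

Choose $N$ so that $u_j=N\phi_j^{-1}$ is twice an isogeny for $j=2,3$. The base change of $M_2\times_AM_3$ by multiplication by $N$ on $A$ is $Y\times A$, where $Y=Y_2\times Y_3$. The covering map is
$$(y_2,y_3,s)\mapsto(u_2(s)\cdot y_2,\ u_3(s)\cdot y_3).$$
Let $P$ be the preimage of $P_0$. Its dimension $2d+1$ is half that of $Y\times A$.

The pullback of $\cO(\Theta)$ to $Y_2\times A$ has the form $L\boxtimes L_A^2$, with $L$ and $L_A$ ample. By (\ref{canonical}), $P$ is connected, it surjects onto $A$, and property 3 holds. Since $H^1(Y_2,\cO)=0$, we also have an exact sequence
$$0\to\cO_A\to H^0(Y_2,L)\otimes L_A^2\to a_*\omega_P\to0.$$
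This gives property 4.

\smallskip\noindent\emph{The $T$-structure.}
For $\tau\in T$, write the pullback of $\theta_2(\tau)-\theta_3(\tau)$ to $Y\times A$ as $\tau_Y+\tau_A$. By additivity of the Chern character, $\theta_1(\tau)+\theta_2(\tau)-\theta_3(\tau)$ vanishes on any family of triangles. This proves property 1.

Let $\beta_j$ be the pullback of $\theta_j(\tau)$ to $A$ by an orbit map. It depends linearly on $v_j$, so $\beta_3=\beta_1+\beta_2$. Translating the triangles by $A$ gives a family over $A\times P$. Take the mixed K\"unneth component of the resulting relation. Since $H^1(A)$ injects into $H^1(P)$, we obtain
$$\beta_2(t,u_2s)=\beta_3(t,u_3s)\qquad\text{for all } s,t\in\Lambda_\Q.$$
Using this twice,
\begin{equation}\label{reduced}
\tau_A(s,s')=\beta_2(u_2s,u_2s')-\beta_3(u_3s,u_3s')=\beta_1(u_2s,u_3s').
\end{equation}

The form $\beta_1$ can be computed from the ideal sheaf of a point, which has Mukai vector $v_1$. Write $\tau=(\rho,\ell,\rho)$ with $\ell\in H^2(B)$. On $H_1(B)\oplus H^1(B)$, Grothendieck--Riemann--Roch gives, up to sign,
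$$\beta_1=\begin{pmatrix}\ell&-\rho\\ \rho&\ell'\end{pmatrix},\qquad \ell\ell'=\ell'\ell=-\tfrac12(\ell,\ell),$$
where $-\ell'$ is the Fourier transform of $\ell$. Hence
$$\begin{pmatrix}\ell'&\rho\\-\rho&\ell\end{pmatrix}\beta_1=\rho^2-\tfrac12(\ell,\ell)=-\tfrac12q(\tau).$$
The isogenies $u_2,u_3$ do not depend on $\tau$, so (\ref{reduced}) shows that $\tau\mapsto\tau_A$ satisfies (T1). For $\tau=\sigma$ the form $\beta_1$ is holomorphic symplectic, and by (\ref{reduced}) so is $\sigma_A$. This is (T2).

Finally, $\sigma_Y$ is symplectic, and $\sigma_Y+\sigma_A$ vanishes on $P$ by property 1. This gives property 2.

\section*{Appendix B}

Here we complete the proof of Proposition \ref{exist}. Suppose that no $\cM^i$ is ramified. By Lemma \ref{support}, every component of their supports is then parallel to $\Delta$ or meets it in a finite set. So there is an open set $A^*\subset A\simeq\Delta$, with finite complement, near which every $\cM^i$ is supported on $\Delta$.

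Use the coordinates $(x,y)$ of section \ref{poincare} near $\Delta$. Through the functions of $y$, the module $\cM^i$ is a coherent $\cO_{A^*}[[\hbar]]$-module, because it is $\hbar$-complete and $\gr\cM^i$ is coherent over $\cO_{A^*}$. The coordinates $x/\hbar$ define a flat connection on $\cM^i_K$, whose de Rham complex is $\RHom(\cC_K,\cM_K^i)$.

By (Q4), on a dense Zariski open set $A^\circ\subset A^*$ each of these complexes reduces to its sheaf of horizontal sections. Shrink $A^\circ$ so that $a$ is smooth over it and the $\cM^i$ are locally free there. Let $n=\dim P-4$ and $\mathbb H=R^na_*\C|_{A^\circ}$. By (\ref{trace}), $\mathbb H\otimes K$ is the sheaf of horizontal sections of $\cM_K^i$ for some $i$.

Take a general complete intersection surface $\Sigma\subset A^*$, and put $\Sigma^\circ=\Sigma\cap A^\circ$. The local system $\mathbb H$ is semisimple. Each irreducible summand $\mathbb L$ stays irreducible on $\Sigma^\circ$, and the map $\mathbb L\to\cM_K^i|_{\Sigma^\circ}$ stays nonzero.

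By GAGA and Grothendieck's existence theorem, $\cM_K^i|_\Sigma$ comes from an algebraic flat bundle on $\Sigma_K$. Choose an abstract isomorphism $\bar K\simeq\C$. It identifies $\Sigma_{\bar K}$ with a complete intersection surface in a complex abelian variety, and such a surface has abelian fundamental group. So, after adjoining a root of $\hbar$, our flat bundle is an iterated extension of flat line bundles. There is thus a nonzero map from $\mathbb L$ to the horizontal sections of one of them, say $(L,\nabla)$, over $\Sigma^\circ$.

Extend $L$ to a line bundle on $\Sigma_R$, and write $\nabla=d+\alpha$ in local trivializations. The polar part of $\alpha$ in $\hbar$ is a global holomorphic one-form on $\Sigma$. Let $s$ be a nonzero local horizontal section. Where its leading coefficient in $\hbar$ does not vanish, $\alpha=-ds/s$ has no pole in $\hbar$. The polar part is therefore zero everywhere, and the horizontal sections of $L$ form a rank one local system on all of $\Sigma$. It follows that $\mathbb L$ has rank one and extends to $\Sigma$.

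Now let $C\subset\Sigma$ be a general hyperplane section. On $C\cap A^\circ$, the polarized variation of Hodge structure $\mathbb H$ is a sum of rank one local systems with trivial local monodromies. By \cite[1.13]{De2} it is a sum of rank one complex variations tensored with constant Hodge structures. Its Hodge bundles are therefore flat, and their canonical extensions to $C$ have degree zero.

By \cite[Theorem 2.6]{Ko}, the bundle $a_*\omega_P|_C$ is the canonical extension of the Hodge bundle of type $(n,0)$. It thus has degree zero, contrary to property 4 of Proposition \ref{lagr}.

\end{document}
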